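\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Sing}{Sing}

\title[Generic Regularity of Nonlocal Minimal Surfaces]{Quantitative Separation and Generic Regularity for Nonlocal Minimal Surfaces}
\author{Claude}
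\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether singularities of \emph{nonlocal} minimal surfaces survive small changes of the exterior datum. Let $n_s^*$ be the largest dimension in which all minimizing cones of the $s$-perimeter are flat. For every $s\in(0,1)$ we prove that minimizers are \emph{generically} smooth up to dimension $n_s^*+2$. This was known up to dimension $n_s^*+1$. The perturbation may be confined to any prescribed exterior set of positive measure. The proof rests on a \emph{quantitative} form of the strict maximum principle, which is superlinear at singular points. For $s$ close to one we improve its exponent and obtain generic smoothness up to dimension $10$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the \emph{generic} regularity of nonlocal minimal surfaces. Let $n\geq 2$ and $s\in(0,1)$, and let $\Omega\subset\R^n$ be a bounded Lipschitz domain. For a measurable \emph{exterior datum} $G\subset\R^n\setminus\Omega$ we consider the problem
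\begin{equation}
\label{eq:main}
\begin{split}
&\mbox{minimize } P_s(E,\Omega):=L(E\cap\Omega,E^c)+L(E\setminus\Omega,E^c\cap\Omega)\\
&\mbox{among all } E\subset\R^n \mbox{ with } E\setminus\Omega=G,
\end{split}
\end{equation}
where $L(A,B):=\int_A\int_B|x-y|^{-n-s}\,dy\,dx$. The problem was introduced by Caffarelli, Roquejoffre and Savin \cite{CRS10}. Minimizers exist, and by \cite{CRS10}, \cite{BFV14} their boundaries are smooth hypersurfaces in $\Omega$ away from a relatively closed set $\Sing E\subset\Omega$.

The size of this set is governed by the largest dimension $n_s^*$ in which every nontrivial minimizing cone is a half-space (we put $n_s^*=\infty$ if there is no largest one). If $n\leq n_s^*$, then $\Sing E$ is empty. Otherwise its Hausdorff dimension is at most
\[
d:=n-n_s^*-1 .
\]
Savin and Valdinoci \cite{SV13} proved that $n_s^*\geq2$ for all $s$, and Caffarelli and Valdinoci \cite{CV13} proved that $n_s^*\geq7$ for $s$ close to one.

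For area minimizing hypersurfaces it is known that a small perturbation of the data removes all singularities in low dimensions. This is due to Hardt--Simon \cite{HS85} and Smale \cite{Sm93} in ambient dimension $8$, to Chodosh--Mantoulidis--Schulze \cite{CMS23}, \cite{CMS24} in dimensions $9$ and $10$, and to Chodosh--Mantoulidis--Schulze--Wang \cite{CMSW25} in dimension $11$. For \eqref{eq:main}, Dipierro, Fern\'andez-Real and Valdinoci recently treated the case of isolated singularities. Informally, their result reads as follows.

\begin{thm*}[\cite{DFV26}]
Minimizers of \eqref{eq:main} are generically unique. If $n=n_s^*+1$, they are generically smooth.
\end{thm*}

From dimension $n_s^*+2$ on, the singular set is no longer known to be discrete. This leads to the following question:
\begin{itemize}
\item[Q:] \emph{Can a small change of the exterior datum also remove singular sets of positive dimension?}
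\end{itemize}
We measure changes of the datum by
\[
\m(A):=\int_A(1+|y|)^{-n-s}\,dy .
\]

\begin{defi}
A family $(G_t)_{t\in[0,1]}$ of exterior data is \emph{admissible} if there is $c_0>0$ such that $G_t\subset G_{t'}$ and $\m(G_{t'}\setminus G_t)\geq c_0(t'-t)$ whenever $t<t'$.
\end{defi}

Our main result gives a positive answer to Q in dimension $n_s^*+2$, for every $s$.

\begin{thm}[Generic regularity]
\label{thm:main}
Let $s\in(0,1)$ and $n>n_s^*$. There exists $\kappa=\kappa(n,s)>0$ such that the following holds for every $\Omega$ and every admissible family $(G_t)$.
\begin{itemize}
\item[(a)] The set of those $t$ for which some minimizer with datum $G_t$ has a singular point in $\Omega$ has Hausdorff dimension at most $d/(1+\kappa)$.
\item[(b)] If $d\geq1+\kappa$, then for almost every $t$ all minimizers $E$ with datum $G_t$ satisfy $\dim_H\Sing E\leq d-1-\kappa$.
\end{itemize}
In particular, if $n\leq n_s^*+2$, then for almost every $t$ all minimizers with datum $G_t$ are smooth in $\Omega$.
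\end{thm}

Thus generic smoothness holds in $\R^4$ for every $s$, and in $\R^9$ for $s$ close to one. In the latter regime we can go further. For $n\geq8$ let
\[
\kappa_n:=\frac{n-3}{2}-\sqrt{\frac{(n-3)^2}{4}-(n-2)}\ \in(1,2] .
\]

\begin{thm}[Exponents close to one]
\label{thm:near}
Let $n\geq8$ and $1<\kappa<\kappa_n$. There exists $s_0=s_0(n,\kappa)<1$ such that for $s\in(s_0,1)$ the assertions (a) and (b) hold with this value of $\kappa$ and with $n-8$ in place of $d$. In particular, if $n\leq10$ and $s$ is close to one, then for almost every $t$ all minimizers with datum $G_t$ are smooth in $\Omega$.
\end{thm}

Admissible families need not have any regularity, and they need not move near $\p\Omega$. The control can therefore be exerted from a small and distant set.

\begin{cor}
\label{cor:local}
Assume that $n\leq n_s^*+2$, or that $n\leq10$ and $s$ is close to one. Let $W\subset\R^n\setminus\Omega$ have positive measure. For every datum $G$ and every $\epsilon>0$ there is a datum $G'$ with $G\triangle G'\subset W$ and $|G\triangle G'|<\epsilon$ all of whose minimizers are smooth in $\Omega$.
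\end{cor}

We do not settle Q in all dimensions. The exponent in Theorem \ref{thm:main} comes from a compactness argument and is not explicit, and Theorem \ref{thm:near} stops one dimension short of the local result in \cite{CMSW25}.

We follow the general scheme of Figalli--Ros-Oton--Serra \cite{FRS20} and of \cite{CMS23}, \cite{CMS24}, which Fern\'andez-Real and Yu \cite{FY23}, \cite{FY25} have implemented for the one-phase problem. It consists of
\begin{itemize}
\item[(i)] a superlinear bound for the rate at which ordered minimizers separate from a singular point,
\item[(ii)] a dimension bound for the union of the singular sets of the whole family,
\item[(iii)] a covering argument.
\end{itemize}
Dimension reduction arguments as in (ii) are carried out for the $s$-perimeter in \cite{DFV26}. The new ingredient is (i). In the local theory it is derived from the behaviour of positive Jacobi fields on singular cones. For Theorem \ref{thm:main} we do not linearize. We thicken the smaller set by balls of variable radius, in the manner of Caffarelli's sup-convolutions \cite{Ca87}. Near a singular point this creates a definite amount of additional volume at every scale, and the nonlocal equation detects that volume at the point of contact.

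The paper is organized as follows. Section \ref{sec:qual} collects the qualitative theory. The separation estimate is proved in Section \ref{sec:sep}, and Theorem \ref{thm:main} in Section \ref{sec:proof}. Section \ref{sec:near} treats exponents close to one and contains the proofs of Theorem \ref{thm:near} and Corollary \ref{cor:local}.

\section{Qualitative Separation and Blow-ups}
\label{sec:qual}

\subsection{Notation and known results}
A set is \emph{minimal in} $\Omega$ if it solves \eqref{eq:main} for its own exterior datum. This property passes to complements and to subdomains. Sets are identified up to null sets, and $\p E$ is the set of points all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure. If $E$ is minimal in $\Omega$, then $|\p E\cap\Omega|=0$ by the density estimates of \cite{CRS10}. We choose the representative for which $E\cap\Omega$ is open and has relative boundary $\p E\cap\Omega$. Cones have their vertex at the origin. We write
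\[
I_\epsilon(E,x):=\int_{|y-x|>\epsilon}\frac{\chi_E(y)-\chi_{E^c}(y)}{|y-x|^{n+s}}\,dy .
\]

We will use the following facts. Unless another reference is given, they are taken from \cite{CRS10}.

\begin{itemize}
\item[(F1)] \emph{Euler--Lagrange inequalities.} Let $E$ be minimal near $x\in\p E$. If $E$ contains a ball which has $x$ on its boundary, then $\limsup_{\epsilon\to0}I_\epsilon(E,x)\leq0$. If $E^c$ contains such a ball, then $\liminf_{\epsilon\to0}I_\epsilon(E,x)\geq0$.

\item[(F2)] \emph{Compactness.} If sets which are minimal in a ball converge in $L^1_{loc}(\R^n)$, then the limit is minimal in that ball. There the boundaries converge locally in the Hausdorff sense, and limits of singular points are singular. Sets which are minimal in $B_{R_j}$ with $R_j\to\infty$ have a convergent subsequence.

\item[(F3)] \emph{Monotonicity.} There is a quantity $\Phi_E(x,r)$, defined for $x\in\p E$ and $B_r(x)$ compactly contained in the domain of minimality, which is invariant under translations and dilations, nondecreasing in $r$, and continuous under the convergence in (F2). If it is constant for $r\in(0,\infty)$, then $E-x$ is a cone. In particular all blow-ups are minimal cones.

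\item[(F4)] \emph{Cylinders.} $E\times\R$ is minimal in all balls if and only if $E$ is.

\item[(F5)] \emph{Lipschitz boundaries} \cite{FV17}. If the boundary of a minimal set is a Lipschitz graph near a point, then it is smooth near that point.

\item[(F6)] \emph{Strict maximum principle} \cite{DSV23}. If $E\subset F$ are minimal in a ball in which $\p E$ and $\p F$ intersect, then $E=F$.
\end{itemize}

\subsection{Ordering of minimizers}
The following comparison argument is standard (cf.\ \cite{DFV26}).

\begin{lem}
\label{lem:order}
Let $(G_t)$ be admissible, and let $E\neq F$ be minimizers with data $G_t$ and $G_{t'}$, where $t\leq t'$. Then one of the two sets contains the other, and $\p E\cap\p F\cap\Omega=\emptyset$. If $t<t'$, then $E\subset F$.
\end{lem}

\begin{proof}
Since $E\setminus F\subset\Omega$, we have
\[
P_s(E\cap F,\Omega)+P_s(E\cup F,\Omega)=P_s(E,\Omega)+P_s(F,\Omega)-2L(E\setminus F,F\setminus E).
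\]
The sets $E\cap F$ and $E\cup F$ are competitors for $E$ and $F$, respectively. Hence $E\setminus F$ or $F\setminus E$ is null. For $t<t'$ the second set is not null. The boundaries are disjoint by (F6).
\end{proof}

\section{Propagation of Separation}
\label{sec:sep}

We now quantify (F6). In this section $c$ and $C$ denote positive constants which depend only on $n$ and $s$.

\begin{prop}
\label{prop:sep}
Let $n\geq2$ and $s\in(0,1)$. There exist $c,\kappa>0$, depending only on $n$ and $s$, with the following property. Let $E\subset F$ be minimal in $B_4$, let $0\in\p E$, and set $m:=\m(F\setminus E)$. Then
\begin{itemize}
\item[(i)] $F$ contains the ball of radius $cm$ about $0$,
\item[(ii)] if $0\in\Sing E$, then $F$ contains the ball of radius $cm^{1/(1+\kappa)}$ about $0$.
\end{itemize}
\end{prop}

Part (i) is a nonlinear relative of the weak Harnack inequality of Cabr\'e and Cozzi \cite{CC19}. We prepare the proof with two lemmas. The first says that near a singular point a minimal set is far from being monotone in a cone of directions.

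\begin{lem}
\label{lem:nonmon}
There is $c_1=c_1(n,s)\in(0,1/4]$ such that the following holds. Let $E$ be minimal in $B_{r/c_1}$ with $0\in\Sing E$, let $|e|=1$, and let $0<\tau\leq c_1^2r$. Then for some $\xi\in B_{1/4}(e)$,
\[
\big|\{x\in B_r\setminus B_{c_1r}:\ x\notin E,\ x+\tau\xi\in E\}\big|\geq c_1\tau r^{n-1}.
\]
\end{lem}

\begin{proof}
By scaling we may take $r=1$. Suppose that the claim fails for $c_1=1/j$ and some $E_j,e_j,\tau_j$, for all $j\geq4$. By (F2), along a subsequence $e_j\to e$ and $E_j\to E$, where $E$ is minimal in all balls and $0\in\Sing E$. Let $\xi\in B_{1/4}(e)$ and $0\leq\psi\in C_c^\infty(B_1\setminus\{0\})$. For large $j$,
\[
\int\psi(x)\,\frac{\chi_{E_j}(x+\tau_j\xi)-\chi_{E_j}(x)}{\tau_j}\,dx\leq\frac{\|\psi\|_{L^\infty}}{j}.
\]
The left hand side converges to $-\int\chi_E\,\p_\xi\psi$. Thus $\p_\xi\chi_E\leq0$ in $B_1\setminus\{0\}$. As $n\geq2$ and $\chi_E$ is bounded, this inequality extends to $B_1$. It holds for an open set of vectors $\xi$, so $\p E$ is a Lipschitz graph near $0$. This contradicts (F5).
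\end{proof}

The second lemma controls the nonlocal mean curvature under a deformation which is conformal at the base point. It requires no regularity of the set.

\begin{lem}
\label{lem:conf}
Let $X\in C_c^\infty(\R^n,\R^n)$ and $\delta>0$ with $\delta\|DX\|_{L^\infty}\leq1/2$, and let $\Psi(x):=x+\delta X(x)$. Assume that $D\Psi(x_0)=\Lambda R$, where $\Lambda>0$ and $R$ is a rotation. Then for every measurable $E$,
\[
\limsup_{\epsilon\to0}\big|I_{\Lambda\epsilon}(\Psi(E),\Psi(x_0))-\Lambda^{-s}I_\epsilon(E,x_0)\big|\leq C\delta N,
\]
where
\[
N:=\int_{\R^n}\frac{|DX(x_0+z)-DX(x_0)|}{|z|^{n+s}}\,dz .
\]
\end{lem}

\begin{proof}
The map $\Psi$ is a diffeomorphism of $\R^n$ with bi-Lipschitz constant at most $2$. The sets $\Psi(B_\epsilon(x_0))$ and $B_{\Lambda\epsilon}(\Psi(x_0))$ differ by a set of measure $O(\epsilon^{n+1})$, whose distance from $\Psi(x_0)$ is comparable to $\epsilon$. A change of variables therefore gives
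\[
I_{\Lambda\epsilon}(\Psi(E),\Psi(x_0))=\int_{|z|>\epsilon}(\chi_E-\chi_{E^c})(x_0+z)\,\frac{\det D\Psi(x_0+z)}{|\Psi(x_0+z)-\Psi(x_0)|^{n+s}}\,dz+O(\epsilon^{1-s}).
\]
With $\beta(z):=|DX(x_0+z)-DX(x_0)|$ we have
\[
|\det D\Psi(x_0+z)-\Lambda^n|\leq C\delta\beta(z),\qquad
\big||\Psi(x_0+z)-\Psi(x_0)|-\Lambda|z|\big|\leq\delta|z|\int_0^1\beta(\theta z)\,d\theta .
\]
Hence the kernel above differs from $\Lambda^{-s}|z|^{-n-s}$ by at most
\[
C\delta|z|^{-n-s}\Big(\beta(z)+\int_0^1\beta(\theta z)\,d\theta\Big).
\]
Since $\int\beta(\theta z)|z|^{-n-s}\,dz=\theta^sN$, the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
We may assume that $m>0$. We treat both parts together. For (i) we take $\kappa=0$, and for (ii) we fix $\kappa\in(0,1/2]$ in Step 4. All constants are independent of $\kappa\in[0,1/2]$.

Fix $\zeta\in C_c^\infty(B_2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on $B_1$. For $\rho\in(0,1/2]$ define
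\[
\langle x\rangle:=(\rho^2+|x|^2)^{1/2},\qquad\varphi(x):=\zeta(x)^2\langle x\rangle^{-\kappa},
\]
and
\[
\delta:=\inf\Big\{\frac{|x-y|}{\varphi(x)}:\ x\in\overline E,\ \varphi(x)>0,\ y\in\overline B_3\setminus F\Big\}.
\]
By (F6) the compact sets $\overline E\cap\overline B_2$ and $\overline B_3\setminus F$ are disjoint, so $\delta\in(0,\infty]$. We claim that
\begin{equation}
\label{eq:claim}
\delta\geq c\min\{m,\rho^{1+\kappa}\}.
\end{equation}
This implies the proposition. Indeed, since $m\leq\m(\R^n)$, we may choose $\rho=c\,m^{1/(1+\kappa)}\leq1/2$. Taking $x=0$ in the definition of $\delta$ then shows that $F$ contains the ball of radius $\min\{3,\delta\rho^{-\kappa}\}\geq c\,m^{1/(1+\kappa)}$ about $0$.

To prove \eqref{eq:claim} we assume that $\delta\leq c_2\rho^{1+\kappa}$, with a small constant $c_2\leq c_1^3$, and show that $\delta\geq cm$.\\

\emph{Step 1: The contact points.}
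The infimum is attained at a pair $(x_0,y_0)$ with $\varphi_0:=\varphi(x_0)>0$. We write $y_0=x_0+\delta\varphi_0e$ with $|e|=1$. Since $\delta\varphi<1$,
\begin{equation}
\label{eq:balls}
B_{\delta\varphi(x)}(x)\subset F\quad\mbox{for all } x\in\overline E \mbox{ with } \varphi(x)>0 .
\end{equation}
In particular $y_0\in\p F$, and $F$ has an interior tangent ball at $y_0$. The function $x\mapsto|x-y_0|-\delta\varphi(x)$ is smooth near $x_0$, nonnegative on $\overline E$, and zero at $x_0$. Its gradient does not vanish there, because $\delta|\nabla\varphi|\leq Cc_2\leq1/2$. Thus $x_0\in\p E$, and $E$ has an exterior tangent ball at $x_0$. By (F1),
\begin{equation}
\label{eq:EL}
\limsup_{\epsilon\to0}I_\epsilon(F,y_0)\leq0\leq\liminf_{\epsilon\to0}I_\epsilon(E,x_0).
\end{equation}

\emph{Step 2: A deformation which is conformal at $x_0$.}
Let $p:=\nabla\varphi(x_0)$ and $\Lambda:=|e+\delta p|$. Choose a rotation $R$ with $\Lambda R^Te=e+\delta p$ and $|R-\mathrm{Id}|\leq C\delta|p|$. The matrix $M:=(\Lambda R-\mathrm{Id})/\delta$ satisfies
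\[
|M|\leq C|p|,\qquad M^Te=p .
\]
Let $h>0$ be such that $\lambda:=h|p|/\varphi_0\leq1$; it will be specified below. Let $\Pi$ be the orthogonal projection onto $e^\perp$, and set
\[
b(x):=\zeta\Big(\frac{2(x-x_0)}{h}\Big)\frac{\Pi M(x-x_0)}{\varphi_0},\qquad\omega:=\frac{e+b}{|e+b|},\qquad X:=\varphi\,\omega .
\]
As $b\perp e$, we have $|e+b|\geq1$. Hence $\omega$ is smooth, $\omega=e$ outside $B_h(x_0)$, and
\begin{equation}
\label{eq:omega}
|D^j(\omega-e)|\leq C\lambda h^{-j}\quad\mbox{for } j=0,1,2 .
\end{equation}
Moreover $|X|=\varphi$, $X(x_0)=\varphi_0e$ and $DX(x_0)=e\,p^T+\Pi M=M$. The map $\Psi(x):=x+\delta X(x)$ therefore satisfies $\Psi(x_0)=y_0$ and $D\Psi(x_0)=\Lambda R$.

We estimate the quantity $N$ of Lemma \ref{lem:conf} in two cases.

\emph{Case A: $|x_0|\leq1/2$.} Put $\ell:=\langle x_0\rangle\in[\rho,1)$ and $h:=\ell/4$. Then $\varphi_0=\ell^{-\kappa}$ and $\lambda\leq\kappa$. On $B_h(x_0)\subset B_1$ the function $\langle x\rangle$ is comparable to $\ell$, so $|D^j\varphi|\leq C\kappa\ell^{-j-\kappa}$ there for $j=1,2$. With \eqref{eq:omega} this yields
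\[
|D^2X|\leq C\kappa\ell^{-2-\kappa}\ \mbox{ in } B_h(x_0),\qquad
|DX|\leq C\kappa\langle x\rangle^{-1-\kappa}+C\chi_{B_2\setminus B_1}\ \mbox{ in }\R^n .
\]
We use the first bound for $|z|<h$ and the second for $|z|\geq h$. Since $1+\kappa\leq3/2<n$, we have $\int_{B_\ell}\langle x\rangle^{-1-\kappa}\,dx\leq C\ell^{n-1-\kappa}$. We obtain
\begin{equation}
\label{eq:NA}
N\leq C\kappa\ell^{-1-\kappa-s}+C .
\end{equation}

\emph{Case B: $|x_0|>1/2$.} Here $|p|\leq C\zeta(x_0)$ and $\varphi_0\geq c\zeta(x_0)^2$. We may thus take $h:=c\,\zeta(x_0)\leq1/4$. On $B_h(x_0)$ we have $\zeta\leq Ch$, and hence $|D^j\varphi|\leq Ch^{2-j}$ for $j=0,1,2$. By \eqref{eq:omega}, the first and second derivatives of $X$ are bounded by $C$ in $B_{1/4}(x_0)$. Outside this ball $X=\varphi e$, and $\|\nabla\varphi\|_{L^1}\leq C$. Consequently
\begin{equation}
\label{eq:NB}
N\leq C .
\end{equation}

In both cases $X$ is supported in $B_2$, $\|DX\|_{L^1}\leq C$ and $\|DX\|_{L^\infty}\leq C\rho^{-1-\kappa}$. For small $c_2$ we thus have $\delta\|DX\|_{L^\infty}\leq1/2$, and Lemma \ref{lem:conf} applies.\\

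\emph{Step 3: Comparison of the two equations.}
By \eqref{eq:balls} and $|X|=\varphi$ we have $\Psi(E)\subset F$ up to a null set. Thus
\[
I_\epsilon(F,y_0)=I_\epsilon(\Psi(E),y_0)+2\int_{(F\setminus\Psi(E))\setminus B_\epsilon(y_0)}\frac{dy}{|y-y_0|^{n+s}} .
\]
Letting $\epsilon\to0$ and using \eqref{eq:EL} and Lemma \ref{lem:conf}, we find
\begin{equation}
\label{eq:upper}
\cI:=\int_{F\setminus\Psi(E)}\frac{dy}{|y-y_0|^{n+s}}\leq C\delta N .
\end{equation}
The map $\Psi$ is the identity outside $B_2$, and $|\Psi(E)\cap B_2|\leq|E\cap B_2|+C\delta\|DX\|_{L^1}$. Since $|y-y_0|\leq3(1+|y|)$, it follows that
\begin{equation}
\label{eq:lower}
\cI\geq cm-C\delta .
\end{equation}
It remains to show that $\cI\leq C\delta$. In Case B, and in Case A with $\kappa=0$, this follows from \eqref{eq:NA}--\eqref{eq:upper}. In particular (i) is proved.\\

\emph{Step 4: The gain near a singular point.}
Suppose that $0\in\Sing E$ and that we are in Case A. We apply Lemma \ref{lem:nonmon} with $r=c_1\ell$ and $\tau=\delta\varphi_0$. This is allowed, as $\tau\leq c_2\rho^{1+\kappa}\ell^{-\kappa}\leq c_1^3\ell$. We obtain $\xi\in B_{1/4}(e)$ and a set $U\subset B_{c_1\ell}\setminus B_{c_1^2\ell}$ such that
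\[
U\cap E=\emptyset,\qquad U+\tau\xi\subset E,\qquad|U|\geq c\tau\ell^{n-1}.
\]
Let $x\in U$ and $x':=x+\tau\xi$. Both points lie in $B_1$, and $\langle x\rangle,\langle x'\rangle\in[c_1^2\ell/2,2\ell]$. If $\kappa$ is small in terms of $n$ and $s$, then this and \eqref{eq:omega} give
\[
\varphi(x')\geq\tfrac34\varphi_0,\qquad|X(x)-\varphi_0e|\leq\tfrac14\varphi_0 .
\]
Therefore
\[
|\Psi(x)-x'|\leq\delta|X(x)-\varphi_0e|+\tau|e-\xi|\leq\tfrac12\tau<\delta\varphi(x').
\]
Since $x'\in E$, \eqref{eq:balls} shows that $\Psi(x)\in F$. Hence $\Psi(U)\subset F\setminus\Psi(E)$. The set $\Psi(U)$ has measure at least $c\tau\ell^{n-1}$ and lies in $B_{4\ell}(y_0)$. So
\[
\cI\geq c\,\delta\ell^{-1-\kappa-s}.
\]
Inserting this into \eqref{eq:NA} and \eqref{eq:upper} gives $\cI\leq C\kappa\,\cI+C\delta$. We fix $\kappa>0$ so small that also $C\kappa\leq1/2$. As $\cI$ is finite, we conclude that $\cI\leq C\delta$. Together with \eqref{eq:lower} this proves \eqref{eq:claim}.
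\end{proof}

\begin{rmk}
Nonlocality is used twice. In \eqref{eq:lower} it lets an arbitrary distant part of $F\setminus E$ act at the contact point. In Step 4 it lets the singularity act there, even if $\p E$ is very flat near $x_0$.
\end{rmk}

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

Fix an admissible family, and let $\cS\subset\Omega$ be the union of the singular sets of all minimizers with data $G_t$, $t\in[0,1]$. By Lemma \ref{lem:order}, each $x\in\cS$ lies on the boundary of exactly one of these minimizers. We call it $E_x$, and we denote the parameter of its datum by $T(x)$.

The argument has three steps. We first show that a singular cone cannot be strictly monotone in any direction (Lemma \ref{lem:cone}). This leads to a dimension bound for $\cS$ (Lemma \ref{lem:dim}). We then estimate the image and the fibres of $T$ (Lemma \ref{lem:cover}). These steps adapt arguments from \cite{FRS20}, \cite{CMS24}, \cite{DFV26}.

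\begin{lem}[Monotone cones]
\label{lem:cone}
Let $\cC$ be a minimal cone with $0\in\Sing\cC$. If $\cC\subset\cC+z$ for some $z\in\R^n$, then $\cC+\lambda z=\cC$ for all $\lambda\in\R$.
\end{lem}

\begin{proof}
By scaling, $\cC\subset\cC+z/k$ for all integers $k\geq1$. Let $A_k:=(\cC+z/k)\setminus\cC$, and fix $R>0$. Since $z/k\in\p(\cC+z/k)$, Proposition \ref{prop:sep}(ii) gives $|A_k\cap B_{R+|z|}|=O(k^{-1-\kappa})$. The set $A_1$ is the union of the translates $A_k+iz/k$, $0\leq i<k$. Hence $|A_1\cap B_R|=O(k^{-\kappa})$ for all $k$, and so $\cC+z=\cC$. The claim follows by scaling.
\end{proof}

\begin{lem}[The union of the singular sets]
\label{lem:dim}
We have $\dim_H\cS\leq d$.
\end{lem}

\begin{proof}
Let $\Theta(x):=\lim_{r\to0}\Phi_{E_x}(x,r)$. We claim that for all $x\in\cS$ and $\epsilon>0$ there is $\varrho>0$ such that, for every $r<\varrho$, the set
\[
\{x'\in\cS\cap B_r(x):\ |\Theta(x')-\Theta(x)|\leq\varrho\}
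\]
lies within distance $\epsilon r$ of an affine plane of dimension at most $d$.

Suppose that this fails at $x=0$ for $\varrho=1/j$ and radii $r_j\to0$. Along a subsequence, $E_0/r_j$ converges to a minimal cone $\cC$ with $0\in\Sing\cC$. Let $V$ be the linear space of translations which preserve $\cC$. By (F4) and the definition of $n_s^*$ we have $\dim V\leq d$. So there are points $x_j\in\cS\cap B_{r_j}$ with $\Theta(x_j)\to\Theta(0)$ and, along a further subsequence, $x_j/r_j\to z\notin V$.

By Lemma \ref{lem:order} we may assume that the sequence $E_{x_j}$ is monotone. After taking complements if necessary, we may also assume that all its members contain $E_0$. Its limit is minimal near $0$, contains $E_0$, and has $0$ on its boundary. By (F6) the limit is $E_0$. We may further assume that $E_{x_j}/r_j$ converges to a set $D\supset\cC$ which is minimal in all balls. For every $R>0$ and every small $r>0$, (F3) gives
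\[
\Theta(0)=\lim_j\Theta(x_j)\leq\lim_j\Phi_{E_{x_j}}(x_j,Rr_j)=\Phi_D(z,R)\leq\lim_j\Phi_{E_{x_j}}(x_j,r)=\Phi_{E_0}(0,r).
\]
Letting $r\to0$, we see that $\Phi_D(z,\cdot)$ is constant. Hence $D=\cC'+z$ for a minimal cone $\cC'$ with $0\in\p\cC'$. Rescaling the inclusion $\cC\subset\cC'+z$ gives $\cC\subset\cC'$, so $\cC'=\cC$ by (F6). Lemma \ref{lem:cone} now shows that $z\in V$. This contradiction proves the claim.

Fix $\epsilon\in(0,1)$. By the claim, $\cS$ is a countable union of sets $S$ on each of which one value of $\varrho$ can be used and $\Theta$ oscillates by at most $\varrho$. For $x\in S$ and $r<\varrho$, the set $S\cap B_r(x)$ is covered by $C\epsilon^{-d}$ balls of radius $\epsilon r$ with centres in $S$, where $C=C(n)$. Iteration gives $\dim_HS\leq d+\log C/\log(1/\epsilon)$. It remains to let $\epsilon\to0$.
\end{proof}

\begin{lem}[Covering]
\label{lem:cover}
Let $S\subset\R^n$ with $\dim_HS\leq d_0$, and let $T:S\to[0,1]$. Assume that for each $x\in S$ there is $C_x$ such that
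\begin{equation}
\label{eq:holder}
|T(x')-T(x)|\leq C_x|x'-x|^{1+\kappa}\quad\mbox{for all } x'\in S .
\end{equation}
Then $\dim_HT(S)\leq d_0/(1+\kappa)$. If $d_0\geq1+\kappa$, then $\dim_HT^{-1}(t)\leq d_0-1-\kappa$ for almost every $t$.
\end{lem}

\begin{proof}
By a countable decomposition we may assume that $C_x\leq C$ on $S$. Let $a>d_0$ and $\epsilon>0$. Cover $S$ by subsets $U_i$ with $\sum_i(\diam U_i)^a\leq\epsilon$. Each $T(U_i)$ lies in an interval $J_i$ of length at most $C(\diam U_i)^{1+\kappa}$. Thus $\sum_i|J_i|^{a/(1+\kappa)}\leq C\epsilon$, which gives the first assertion. If $d_0\geq1+\kappa$, then also
\[
\int_0^1\sum_{i:\,t\in J_i}(\diam U_i)^{a-1-\kappa}\,dt\leq C\epsilon .
\]
By Fatou's lemma, $\mathcal H^{a-1-\kappa}(T^{-1}(t))=0$ for almost every $t$. We let $a\downarrow d_0$ along a sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:dim} and \ref{lem:cover} it suffices to verify \eqref{eq:holder} on $\cS$. Let $x,x'\in\cS$ with $T(x')>T(x)$. Then $E_x\subset E_{x'}$, $x'\notin E_{x'}$, and $\m(E_{x'}\setminus E_x)\geq c_0(T(x')-T(x))$. We rescale a ball about $x$ contained in $\Omega$ to $B_4$. This changes $\m$ by at most a factor depending on that ball. Proposition \ref{prop:sep}(ii) then gives \eqref{eq:holder}. If $T(x')<T(x)$, we apply the same argument to the complements.
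\end{proof}

\section{Extension to Exponents Close to One}
\label{sec:near}

For $s$ close to one we improve the exponent in \eqref{eq:holder} by comparison with the local theory. The iteration below is modelled on \cite{CMS23}, \cite{CMS24}. We need two results which are uniform in $s$.

\begin{itemize}
\item[(G1)] \cite{ADM11}, \cite{CV11}. Let $s_j\to1$ and $R_j\to\infty$, and let $E_j$ be minimal for $P_{s_j}$ in $B_{R_j}$. Then a subsequence converges in $L^1_{loc}$ to a set which minimizes the classical perimeter, and the boundaries converge locally in the Hausdorff sense.

\item[(G2)] \cite{CV13}, see also \cite{FFMMM15}. There are $\epsilon_0,\alpha\in(0,1)$, independent of $s\in[1/2,1)$, with the following property. If $E$ is minimal in $B_1$, $0\in\p E$ and $\p E\cap B_1\subset\{|x_n|\leq\epsilon_0\}$, then $\p E$ is a $C^{1,\alpha}$ graph in a fixed smaller ball, with a uniform bound on its norm.
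\end{itemize}
We decrease $\epsilon_0$ so that De Giorgi's theorem gives the same conclusion for minimizers of the classical perimeter. For such minimizers in $\R^n$ we also recall that the regular part of the boundary is connected \cite{BG72}, and that two nested ones with a common boundary point coincide \cite{Si87}.

\subsection{Linearization}
If $D$ minimizes the classical perimeter, we denote the regular part of $\p D$ by $\Sigma$ and its second fundamental form by $A$. A \emph{supersolution} is a lower semicontinuous function $w:\Sigma\to[0,\infty]$ which satisfies $\Delta_\Sigma w+|A|^2w\leq0$ in the viscosity sense.

\begin{lem}
\label{lem:lin}
Let $E_j\subset F_j$ be as in (G1), and assume that both sequences converge to the same set $D$. Let $\delta_j>0$ with $\delta_j\to0$. Then
\[
w(x):=\inf\Big\{\liminf_{j\to\infty}\frac{\dist(x_j,\p F_j)}{\delta_j}:\ x_j\in\p E_j,\ x_j\to x\Big\},\qquad x\in\Sigma,
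\]
is a supersolution.
\end{lem}

\begin{proof}
The function $w$ is lower semicontinuous by construction. We work near a point of $\Sigma$. By (G2), after a rigid motion and a fixed dilation, the sets $E_j$, $F_j$ and $D$ are the subgraphs of smooth functions $u_j\leq v_j$ and $u$ in the cylinder $B_3'\times(-3,3)$. Here $B_r'$ denotes a ball in $\R^{n-1}$. These functions may be assumed to have $C^{1,\alpha}$ norm as small as we please, and $u_j,v_j\to u$ in $C^1$.

Let $f_s(q):=\int_0^q(1+t^2)^{-(n+s)/2}\,dt$ and $Z:=B_1'\times(-1,1)$. We abbreviate $s=s_j$. Integrating in the vertical variable in (F1), we find for $|x|<1$ that
\begin{equation}
\label{eq:graph}
\cN_s[u_j](x):=\mathrm{p.v.}\int_{B_1'}f_s\Big(\frac{u_j(x+z)-u_j(x)}{|z|}\Big)\frac{dz}{|z|^{n-1+s}}=-\cT_{E_j}(x,u_j(x)),
\end{equation}
where
\[
\cT_E(P):=\frac12\int_{\R^n\setminus Z}\frac{(\chi_E-\chi_{E^c})(P+y)}{|y|^{n+s}}\,dy .
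\]
The same holds for $v_j$ and $F_j$. The term $\cT_E$ is increasing in $E$. It is bounded and Lipschitz in $P$, uniformly in $E$ and $s\geq1/2$, because its kernel is integrable and of bounded variation.\\

\emph{Step 1: Uniform bounds in $C^{2,\alpha/2}$.}
We follow the bootstrap argument of \cite{BFV14}. Since $f_s$ is odd, symmetrization in $z$ turns \eqref{eq:graph} into
\[
\int_{B_1'}a(x,z)\,\frac{u_j(x+z)+u_j(x-z)-2u_j(x)}{|z|^{n+s}}\,dz=-2\cT_{E_j}(x,u_j(x)).
\]
Here $a(x,z)$ is the mean of $f_s'$ between the forward and the backward difference quotient of $u_j$. It is even in $z$, uniformly close to $1$, and uniformly $C^\alpha$ in $x$. We set $a=1$ for $|z|\geq1$. For small $h\in\R^{n-1}$ consider $|h|^{-\alpha}(u_j(\cdot+h)-u_j)$, multiplied by a cutoff which equals $1$ on $B'_{3/2}$. In $B_{1/4}'$ this function solves the linear equation with kernel $(1-s)a(x+h,z)|z|^{-n-s}$, and the right hand side is bounded by $C(1+\|D^2u_j\|_{L^\infty(B_2')})$.

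We now use the Cordes--Nirenberg estimate of Caffarelli and Silvestre \cite[Theorem 61]{CS11}. For such equations it bounds the interior $C^{1,\gamma}$ norm of a solution by the supremum norms of the solution and of the right hand side. For each fixed $\gamma<1$ the constant is uniform as $s\to1$. With $\gamma=1-\alpha/2$ we obtain
\[
\|u_j\|_{C^{2,\alpha/2}(B'_{1/16})}\leq C(1+\|D^2u_j\|_{L^\infty(B_2')}).
\]
By interpolation, $\|D^2u_j\|_{L^\infty(B'_{1/16})}\leq\epsilon\|D^2u_j\|_{L^\infty(B'_2)}+C_\epsilon$ for every $\epsilon>0$. The hypotheses persist when we zoom in at any point of the graph, so the scaled form of this inequality holds in all small balls. Each $u_j$ is smooth, and hence the usual absorption argument bounds $D^2u_j$ locally. After a further fixed dilation, the functions $u_j$ are therefore bounded in $C^{2,\alpha/2}(B_3')$.\\

\emph{Step 2: Passage to the limit.}
Let $\tilde w$ be the lower relaxed limit of $(v_j-u_j)/\delta_j$. By the convergence in $C^1$ we have $\tilde w(x)=(1+|\nabla u(x)|^2)^{1/2}\,w(x,u(x))$. It thus suffices to show that $\tilde w$ is a viscosity supersolution of the minimal surface equation linearized at $u$.

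Let $\psi$ be smooth and touch $\tilde w$ strictly from below at a point. After recentring and dilating, we may assume that this point is $0$ and that $\psi<\tilde w$ in $\overline{B_2'}\setminus\{0\}$. Along a subsequence there are $x_j\to0$ and constants $k_j\to0$ such that $u_j+\delta_j(\psi+k_j)\leq v_j$ in $B_2'$, with equality at $x_j$. The monotonicity of $f_s$ and of $\cT$ gives
\[
\cN_s[u_j+\delta_j\psi](x_j)-\cN_s[u_j](x_j)\leq\cT_{E_j}(x_j,u_j(x_j))-\cT_{F_j}(x_j,v_j(x_j))\leq C\delta_j .
\]
We multiply by $(1-s)/\delta_j$. The right hand side then tends to zero. The left hand side is the mean over $\lambda\in[0,1]$ of $(1-s)$ times the derivative of $\cN_s$ at $U=u_j+\lambda\delta_j\psi$ in the direction $\psi$. In polar coordinates $z=r\vartheta$, this derivative is the integral with respect to $r^{-1-s}\,dr\,d\vartheta$ of
\begin{align*}
&f_s'(\nabla U\cdot\vartheta)\,\nabla\psi\cdot\vartheta\\
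&\quad+\frac r2\Big(f_s'(\nabla U\cdot\vartheta)\,D^2\psi(\vartheta,\vartheta)+f_s''(\nabla U\cdot\vartheta)\,(\nabla\psi\cdot\vartheta)\,D^2U(\vartheta,\vartheta)\Big)+O(r^{1+\alpha/2}),
\end{align*}
where the error is uniform by Step 1. The first term is odd in $\vartheta$, and $(1-s)\int_0^1r^{-s}\,dr=1$. The left hand side therefore converges to the derivative at $u$, in the direction $\psi$ and at the point $0$, of the operator
\[
U\mapsto\frac12\int_{S^{n-2}}\frac{D^2U(\vartheta,\vartheta)}{(1+(\nabla U\cdot\vartheta)^2)^{(n+1)/2}}\,d\vartheta=c_n\,\nabla\cdot\frac{\nabla U}{\sqrt{1+|\nabla U|^2}},\qquad c_n>0 .
\]
This derivative is thus nonpositive, as required.
\end{proof}

The growth of supersolutions towards the vertex of a cone is known from \cite{Si08}, \cite{Wa24}, \cite{CMS23}. We include the short proof of the version that we need.

\begin{lem}
\label{lem:growth}
Let $\cC\subset\R^n$ be a cone which minimizes the classical perimeter and is singular at $0$. Let $w\not\equiv0$ be a supersolution on $\Sigma$, let $K\subset\Sigma$ be compact, and let $0<\kappa<\kappa_n$. Then $\theta^\kappa\inf_{\theta K}w\to\infty$ as $\theta\to0$.
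\end{lem}

\begin{proof}
We may assume that $w\not\equiv\infty$. Since $\Sigma$ is connected, $w$ is then positive, locally integrable, and a supersolution in the sense of distributions. Fix $\kappa'\in(\kappa,\kappa_n)$. Then
\[
\mu:=\kappa'(n-3-\kappa')<\kappa_n(n-3-\kappa_n)=n-2 .
\]
By Zhu's extension \cite{Zh18} of Simons' eigenvalue estimate to singular links, the bottom of the spectrum of $-\Delta-|A|^2$ on $\Sigma\cap\p B_1$ is at most $-(n-2)$. Hence some smooth, relatively compact subdomain of $\Sigma\cap\p B_1$ has first Dirichlet eigenvalue below $-\mu$. Let $\psi\geq0$ be the corresponding eigenfunction, extended by zero. Then $g(r):=\int w(r\vartheta)\psi(\vartheta)\,d\vartheta$ satisfies
\[
g''+\frac{n-2}{r}\,g'+\frac{\mu}{r^2}\,g\leq0\quad\mbox{in }(0,\infty)
\]
in the sense of distributions. This means that $r^{\kappa'}g$ is a concave function of the variable $r^{-(n-3-2\kappa')}\in(0,\infty)$. Being positive, it is nondecreasing in this variable. So $g(r)\geq cr^{-\kappa'}$ for almost every $r\leq2$. The weak Harnack inequality, applied to $w(\theta\,\cdot)$ on a fixed connected and relatively compact part of $\Sigma$, gives
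\[
\inf_{\theta K}w\geq c\int_1^2g(\theta r)\,dr\geq c\,\theta^{-\kappa'}\quad\mbox{for }\theta\leq1,
\]
with $c>0$ independent of $\theta$.
\end{proof}

\subsection{Improved separation}
There is $\rho_0=\rho_0(n)\in(0,1/4)$ with the following property. Every nontrivial cone $\cC$ which minimizes the classical perimeter has a point $y_{\cC}\in\p\cC\cap\p B_{3/2}$ such that $\p\cC\cap B_{2\rho_0}(y_{\cC})$ lies within distance $\epsilon_0\rho_0/4$ of a hyperplane. Indeed, these cones form a compact set, each has regular points on $\p B_{3/2}$, and the convergence is smooth near regular points.

For a set $E$ and $r>0$, let $K_r(E)$ be the set of points $y\in\p E$ with $r\leq|y|\leq2r$ for which $\p E\cap B_{\rho_0r}(y)$ lies within distance $\epsilon_0\rho_0r$ of a hyperplane through $y$. For $E\subset F$ we put
\[
\sigma(r):=\inf\{\dist(y,\p F):\ y\in K_r(E)\}.
\]

\begin{lem}
\label{lem:step}
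Let $n\geq8$ and $0<\kappa<\kappa_n$. There is $\eta=\eta(n,\kappa)\in(0,1/10]$ such that the following holds for $s>1-\eta$. Let $E$ be minimal in $B_{1/\eta}$ with $0\in\Sing E$, and assume that $E$ differs from some cone by a set of measure at most $\eta$ in $B_{1/\eta}$. Then $K_1(E)\neq\emptyset$. If moreover $F\supsetneq E$ is minimal in $B_{1/\eta}$ and $\dist(0,\p F)\leq\eta$, then
\[
\sigma(\theta)\geq\theta^{-\kappa}\sigma(1)\quad\mbox{for some }\theta\in[\eta,1/2].
\]
\end{lem}

\begin{proof}
Consider a sequence of counterexamples with $\eta=1/j$. By (G1) we may assume that $E_j$ converges to a cone $\cC$ which minimizes the classical perimeter. By (G2), $\cC$ is singular at $0$. For large $j$, all points of $\p E_j$ in a fixed small neighbourhood of $y_{\cC}$ belong to $K_1(E_j)$. In particular the first assertion holds, so the second one must fail.

A subsequence of $F_j$ converges to a perimeter minimizing set which contains $\cC$ and has $0$ on its boundary. This set equals $\cC$. Thus $\delta_j:=\sigma_j(1)\to0$, and $\delta_j>0$ by (F6). Let $w$ be the supersolution from Lemma \ref{lem:lin}. It satisfies $w(y_{\cC})\geq1$.

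By the choice of $\epsilon_0$, the set $K:=K_1(\cC)$ is a compact subset of $\Sigma$. Lemma \ref{lem:growth} provides $\theta\in(0,1/2]$ with $\inf_{\theta K}w>\theta^{-\kappa}$. All limits of points in $K_\theta(E_j)$ belong to $K_\theta(\cC)=\theta K$. By the definition of $w$ it follows that $\sigma_j(\theta)\geq\theta^{-\kappa}\delta_j$ for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:near}]
Let $\eta$ be as in Lemma \ref{lem:step}. Choose $s_0\geq1-\eta$ so that $n_s^*\geq7$ for $s>s_0$. By Lemma \ref{lem:dim}, the set $\cS$ is empty or has dimension at most $n-8$. By Lemma \ref{lem:cover} it remains to verify \eqref{eq:holder} with the present value of $\kappa$.

Let $x\in\cS$. After a translation, $x=0$. We write $E:=E_0$. All blow-ups of $E$ are cones. Hence there is $r_0>0$ such that $B_{r_0/\eta}\subset\Omega$ and $E/r$ satisfies the hypotheses of Lemma \ref{lem:step} for all $r\leq r_0$.

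Let $x'\in\cS$ with $T(x')\neq T(0)$. Since $T$ is bounded, we may assume that $|x'|\leq\eta r_0$. After taking complements if necessary, $F:=E_{x'}$ contains $E$. As long as $r_k\geq|x'|/\eta$, Lemma \ref{lem:step} applies at scale $r_k$ and yields $r_{k+1}\in[\eta r_k,r_k/2]$ with
\[
r_{k+1}^\kappa\,\sigma(r_{k+1})\geq r_k^\kappa\,\sigma(r_k).
\]
The process stops at a radius $r_k\in[|x'|,|x'|/\eta)$. As $K_{r_k}(E)\neq\emptyset$ and $x'\in\p F$, we have $\sigma(r_k)\leq3r_k$. Therefore
\[
r_0^\kappa\,\sigma(r_0)\leq3\,(|x'|/\eta)^{1+\kappa}.
\]
On the other hand, Proposition \ref{prop:sep}(i), applied at the points of $K_{r_0}(E)$, gives
\[
\sigma(r_0)\geq c\,\m(F\setminus E)\geq c\,|T(x')-T(0)|,
\]
with $c>0$ independent of $x'$. This proves \eqref{eq:holder}. For $n\leq10$ we have $n-8\leq2<1+\kappa$, so $T(\cS)$ is a null set.
\end{proof}

\subsection{Localized perturbations}

\begin{proof}[Proof of Corollary \ref{cor:local}]
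We may assume that $n>n_s^*$. After shrinking $W$, we may also assume that it is bounded, that $0<|W|<\epsilon$, and that it is either contained in $G$ or disjoint from $G$. By taking complements we reduce to the second case. Slicing $W$ by parallel half-spaces, we find increasing sets $W_t\subset W$ with $|W_t|=t|W|$. The family $G_t:=G\cup W_t$ is admissible. By Theorem \ref{thm:main} or Theorem \ref{thm:near}, $G'=G_t$ has the required properties for almost every $t$.
\end{proof}

\begin{thebibliography}{FFMMM15}

\bibitem[ADM11]{ADM11} L.~Ambrosio, G.~De Philippis and L.~Martinazzi. Gamma-convergence of nonlocal perimeter functionals. \emph{Manuscripta Math.} 134 (2011).

\bibitem[BFV14]{BFV14} B.~Barrios, A.~Figalli and E.~Valdinoci. Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 13 (2014).

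\bibitem[BG72]{BG72} E.~Bombieri and E.~Giusti. Harnack's inequality for elliptic differential equations on minimal surfaces. \emph{Invent. Math.} 15 (1972).

\bibitem[CC19]{CC19} X.~Cabr\'e and M.~Cozzi. A gradient estimate for nonlocal minimal graphs. \emph{Duke Math. J.} 168 (2019).

\bibitem[Ca87]{Ca87} L.~Caffarelli. A Harnack inequality approach to the regularity of free boundaries. Part I: Lipschitz free boundaries are $C^{1,\alpha}$. \emph{Rev. Mat. Iberoamericana} 3 (1987).

\bibitem[CRS10]{CRS10} L.~Caffarelli, J.-M.~Roquejoffre and O.~Savin. Nonlocal minimal surfaces. \emph{Comm. Pure Appl. Math.} 63 (2010).

\bibitem[CS11]{CS11} L.~Caffarelli and L.~Silvestre. Regularity results for nonlocal equations by approximation. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem[CV11]{CV11} L.~Caffarelli and E.~Valdinoci. Uniform estimates and limiting arguments for nonlocal minimal surfaces. \emph{Calc. Var. Partial Differential Equations} 41 (2011).

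\bibitem[CV13]{CV13} L.~Caffarelli and E.~Valdinoci. Regularity properties of nonlocal minimal surfaces via limiting arguments. \emph{Adv. Math.} 248 (2013).

\bibitem[CMS23]{CMS23} O.~Chodosh, C.~Mantoulidis and F.~Schulze. Generic regularity for minimizing hypersurfaces in dimensions 9 and 10. arXiv:2302.02253.

\bibitem[CMS24]{CMS24} O.~Chodosh, C.~Mantoulidis and F.~Schulze. Improved generic regularity of codimension-1 minimizing integral currents. \emph{Ars Inven. Anal.} (2024).

\bibitem[CMSW25]{CMSW25} O.~Chodosh, C.~Mantoulidis, F.~Schulze and Z.~Wang. Generic regularity for minimizing hypersurfaces in dimension 11. Preprint, 2025.

\bibitem[DFV26]{DFV26} S.~Dipierro, X.~Fern\'andez-Real and E.~Valdinoci. Nonlocal minimal surfaces are generically unique, and smooth in one extra dimension. arXiv:2607.07154.

\bibitem[DSV23]{DSV23} S.~Dipierro, O.~Savin and E.~Valdinoci. A strict maximum principle for nonlocal minimal surfaces. arXiv:2308.01697.

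\bibitem[FY23]{FY23} X.~Fern\'andez-Real and H.~Yu. Generic properties in free boundary problems. Preprint, 2023.

\bibitem[FY25]{FY25} X.~Fern\'andez-Real and H.~Yu. Linearized equation and generic regularity in the Alt--Caffarelli problem. Preprint, 2025.

\bibitem[FFMMM15]{FFMMM15} A.~Figalli, N.~Fusco, F.~Maggi, V.~Millot and M.~Morini. Isoperimetry and stability properties of balls with respect to nonlocal energies. \emph{Comm. Math. Phys.} 336 (2015).

\bibitem[FRS20]{FRS20} A.~Figalli, X.~Ros-Oton and J.~Serra. Generic regularity of free boundaries for the obstacle problem. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 132 (2020).

\bibitem[FV17]{FV17} A.~Figalli and E.~Valdinoci. Regularity and Bernstein-type results for nonlocal minimal surfaces. \emph{J. Reine Angew. Math.} 729 (2017).

\bibitem[HS85]{HS85} R.~Hardt and L.~Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.} 362 (1985).

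\bibitem[SV13]{SV13} O.~Savin and E.~Valdinoci. Regularity of nonlocal minimal cones in dimension 2. \emph{Calc. Var. Partial Differential Equations} 48 (2013).

\bibitem[Si87]{Si87} L.~Simon. A strict maximum principle for area minimizing hypersurfaces. \emph{J. Differential Geom.} 26 (1987).

\bibitem[Si08]{Si08} L.~Simon. A general asymptotic decay lemma for elliptic problems. In \emph{Handbook of Geometric Analysis, No.~1}, International Press, 2008.

\bibitem[Sm93]{Sm93} N.~Smale. Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds. \emph{Comm. Anal. Geom.} 1 (1993).

\bibitem[Wa24]{Wa24} Z.~Wang. Mean convex smoothing of mean convex cones. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem[Zh18]{Zh18} J.~J.~Zhu. First stability eigenvalue of singular minimal hypersurfaces in spheres. \emph{Calc. Var. Partial Differential Equations} 57 (2018).

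\end{thebibliography}

\end{document}
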